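\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Equidistribution of thin pieces of horospheres]{On the uniform equidistribution of thin pieces of horospheres in hyperbolic manifolds of infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

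\begin{abstract}
We prove that hypersurface pieces of expanding horospheres become equidistributed, uniformly and at a polynomial rate, in a class of convex cocompact hyperbolic manifolds. In dimension 3 the pieces are curves, and the class contains almost every Schottky manifold of critical exponent larger than one. This is an infinite volume counterpart of theorems of Ratner and Shah. We deduce a criterion for the density of geodesic hyperplanes, and results on all slices and all one-dimensional projections of the limit set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M=\Gamma\backslash\HH^{n+1}$ be a hyperbolic manifold, where $\HH^{n+1}=\{(x,y)\mid x\in\R^n,\ y>0\}$. If $M$ has finite volume and a cusp at infinity, the closed horosphere at height $y$ becomes equidistributed as $y\to0$. Hejhal \cite{hej} asked how small a piece of it can be and still have this property. Str\"ombergsson \cite{str} (for $n=1$) and S\"odergren \cite{sod} (for all $n$) proved that any box with all sides at least $y^{1/2-\ve}$ will do. Their error terms are governed by the shortest side, and give no information once the box collapses to a piece of lower dimension. Such pieces are covered instead by the theorems of Ratner \cite{rat} and Shah \cite{shah}. Polynomial rates in Ratner's theorem have recently been found for several arithmetic quotients; see \cite{LMW}, \cite{yang} and \cite{LMY}.

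In infinite volume the theory of full-dimensional pieces is well developed, through the work of Roblin \cite{rob}, Kontorovich and Oh \cite{KO}, and Mohammadi and Oh \cite{MO1}. For pieces of lower dimension there is no substitute for Ratner's measure classification. The closest result known to us concerns almost every orbit: Mohammadi and Oh \cite{MO2} showed that the one-parameter unipotent flow over a convex cocompact 3-manifold of critical exponent $>1$ is ergodic for the Burger--Roblin measure. Our aim here is an equidistribution theorem in infinite volume which holds for \emph{every} piece of codimension one, with a uniform polynomial rate.

Throughout, $n\geq2$, $G$ is the group of orientation preserving isometries of $\HH^{n+1}$, and $\Gamma\subset G$ is torsion-free, non-elementary and convex cocompact (possibly cocompact). We write $\Lambda$ for its limit set, $\delta$ for its critical exponent, and $X=\Gamma\backslash G$ for the frame bundle of $M$. Let $u_x\in G$ be translation by $x\in\R^n$ and let $a_y\in G$ be dilation by $y$. We let $m$ be the Burger--Roblin measure on $X$ which is invariant under the $u_x$ (normalized in Section \ref{apriori}), and $\mu_g$ the Patterson--Sullivan measure on the horosphere $\{gu_x\}\cong\R^n$.

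We identify $G$ with $\SO_0(n+1,1)$, acting on $\R^{n+2}$ with its Lorentz form $\langle\cdot,\cdot\rangle$. The oriented geodesic hyperplanes $\Pi_v\subset\HH^{n+1}$, and their boundary spheres $C_v$, are parametrized by
\[
\cS=\{v\in\R^{n+2}\mid\langle v,v\rangle=1\}.
\]
Hyperplanes with a large stabilizer obstruct equidistribution, and so we introduce
\[
\delta_*=\sup_{v\in\cS}\ \big(\text{critical exponent of the stabilizer }\Gamma_v\big).
\]
We also have to exclude approximate stabilizers of Liouville type. Call $\Gamma$ \emph{Diophantine} if there is $A>0$ such that, for all large $T$ and all $v\in\cS$ with $\|v\|\leq T$, the elements $\gamma\in\Gamma$ satisfying $\|\gamma\|\leq T$ and $\|\gamma v-v\|\leq T^{-A}$ have a common fixed point in $\cS$. Every group with algebraic matrix entries is Diophantine. For $n=2$, almost every Schottky group is Diophantine and has $\delta_*=0$. Both facts are proved in Section \ref{dioph}.

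By a \emph{piece} with constant $B$ we mean a $C^2$ map $\phi:\B\to\R^n$, defined on a box $\B\subset\R^{n-1}$ whose longest side $\ell$ is at most $1$, such that $\|\phi\|_{C^2}\leq B$ and $|\phi(s)-\phi(s')|\geq|s-s'|/B$ for all $s,s'\in\B$.

\begin{thm}\label{thmA}
Assume that $\Gamma$ is Diophantine, that $\delta>n-1$ and that $\delta_*<\delta-1$. Then there exist $\kappa>0$ and $r\in\Z_{>0}$ with the following property. For every $g\in G$ and every piece $\phi$ there is a finite measure $\mu_{g,\phi}$, supported on $\{s\in\B\mid g\phi(s)\in\Lambda\}$, such that for all $f\in C_c^\infty(X)$ and $0<y\leq\ell$,
\begin{equation}\label{main}
y^{\delta-n}\int_{\B}f(\Gamma gu_{\phi(s)}a_y)\,ds=\mu_{g,\phi}(\B)\,m(f)+O\Big(\|f\|_{C^r}\,\ell^{\delta-1}(y/\ell)^{\kappa}\Big).
\end{equation}
The implied constant depends only on $\Gamma$, $B$ and a compact subset of $X$ containing $\Gamma g$ and the support of $f$.
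\end{thm}

The measure $\mu_{g,\phi}$ is the slice of $\mu_g$ along $\phi$, obtained by mollifying $\mu_g$, restricting to the piece, and passing to the limit. The existence of this limit for every piece is part of the theorem. The conclusion is false whenever $\delta_*>\delta-1$; cf.\ Remark \ref{final}. For $n=2$ and $\Gamma$ cocompact with $\delta_*<1$, straight pieces give a polynomial rate of equidistribution for all orbits of the one-parameter unipotent flow, whether or not $\Gamma$ is arithmetic.

The main term in \eqref{main} can vanish, and our second theorem says when it does. Let $\cS_\Lambda=\{v\in\cS\mid C_v\cap\Lambda\neq\emptyset\}$.

\begin{thm}\label{thmB}
Let $\Gamma$ be as in Theorem \ref{thmA}. There exist $\kappa>0$ and a non-empty $\Gamma$-invariant open subset $\cO$ of $\cS$ such that the following holds.
\begin{enumerate}
\item[(i)] If $v\in\cO$, then $C_v\cap\Lambda$ has positive and finite Hausdorff measure in dimension $\delta-1$, and $\Gamma v$ is dense in $\cS_\Lambda$. In particular $\Pi_v$ has dense image in $M$.
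\item[(ii)] If $v\in\cS_\Lambda\setminus\cO$, then $C_v\cap\Lambda$ has upper box dimension at most $\delta-1-\kappa$, and $\Gamma v$ is nowhere dense in $\cS_\Lambda$.
\end{enumerate}
Moreover, if $\infty\notin\Lambda$, the orthogonal projection of $\mu_e$ onto any line in $\R^n$ has a H\"older continuous density, and the projection of $\Lambda$ is the closure of its interior.
\end{thm}

On the way we prove a bound for slices which needs no assumption on $\delta$ or $\delta_*$.

\begin{thm}\label{thmC}
If $\Gamma$ is Diophantine, then for every $v\in\cS$ the upper box dimension of $C_v\cap\Lambda$ is at most $\max(\delta-1,\delta_*,n-2)$.
\end{thm}

Let us compare these statements with earlier work. Closures of geodesic planes were classified by McMullen, Mohammadi and Oh \cite{MMO1}, \cite{MMO2} in the convex core of an acylindrical 3-manifold, and by Lee and Oh \cite{LO} in manifolds with Fuchsian ends. Those arguments start from the fact that the geometry of $M$ forces the relevant slices of $\Lambda$ to be thick. Theorem \ref{thmB} applies also when $\Lambda$ is a Cantor set. For $n=2$, Theorem \ref{thmC} is a Kleinian analogue of Furstenberg's slicing conjecture, which was proved by Shmerkin \cite{shm} and Wu \cite{wu}, and our Diophantine condition is modelled on Hochman's exponential separation \cite{hoch}. As for projections of dynamically defined sets, the method of Hochman and Shmerkin \cite{HS} gives their dimension, while Moreira and Yoccoz \cite{MY} obtain interior points for generic sums of Cantor sets.

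Our proof follows the three stages of Lindenstrauss, Mohammadi and Wang \cite{LMW}: a closing lemma, an increase of dimension, and an $L^2$ estimate. The second stage is an entropy version of the multislicing argument of B\'enard and He \cite{BH}, and like theirs it rests on Bourgain's projection theorem. The new difficulty is that most of the piece escapes to infinity, at a rate which is unknown and which varies from piece to piece. Hence there is no random walk to work with. We therefore normalize by the \emph{largest} growth exponent $\sigma$ of orbit points near a hyperplane. Maximality bounds the branching both forward and backward in time, and this turns out to be all that the dimension argument requires. The argument is then used twice, first to show that $\sigma=\delta-1$ and then to gain a power in \eqref{main}.

We do not treat manifolds with cusps, nor equidistribution when $\delta_*\geq\delta-1$. The latter case includes all convex cocompact subgroups of Bianchi groups with $\delta>1$, as we shall see in Remark \ref{final}.

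\section{Preliminaries}

\subsection{Basic set-up}

Logarithms are to base $2$, and hyperbolic distance $d$ is divided by $\ln2$. Let $o=(0,1)\in\HH^{n+1}$, viewed also as a vector with $\langle o,o\rangle=-1$. We give $\R^{n+2}$ the Euclidean norm $\|z\|^2=\langle z,z\rangle+2\langle z,o\rangle^2$. With $|g|=d(o,go)$, the operator norm of $g\in G$ is $\|g\|=2^{|g|}$. The boundary of $\HH^{n+1}$ is identified with the sphere of null vectors $\xi$ having $\langle\xi,o\rangle=-1$. Then $\Pi_v$ and $C_v$ are cut out by $v^\perp=\{z\mid\langle z,v\rangle=0\}$. We let $v_0\in\cS$ correspond to the hyperplane $x_n=0$, and denote its stabilizer in $G$ by $H$. The sets
\[
\cS_R=\{v\in\cS\mid d(o,\Pi_v)\leq R\},\qquad X_R=\{\Gamma g\mid d(go,\Gamma o)\leq R\}
\]
are compact. We always assume $R\geq1$.

For $|g|>0$ let $\xi_g$ and $\xi_g'$ be the forward and backward endpoints of the geodesic from $o$ through $go$. Up to a Euclidean isometry, $g^{-1}$ multiplies $\xi_g$ by $2^{-|g|}$, multiplies $\xi_g'$ by $2^{|g|}$, and fixes their orthogonal complement. Hence
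\begin{equation}\label{cartan}
2^{|g|}|\langle z,\xi_g\rangle|+\dist(z,\R\xi_g)\ll\|g^{-1}z\|\qquad(z\in\R^{n+2}).
\end{equation}

We use the following standard properties of $\Gamma$ (cf.\ \cite{sul}). The number of $\gamma\in\Gamma$ with $|\gamma|\leq t$ is $\asymp2^{\delta t}$. The word length of $\gamma$ is $O(|\gamma|)$. All orbits of $\Gamma$ in $\HH^{n+1}$ are uniformly separated. Finally there is a constant $D$ such that a geodesic segment or ray stays within $R+D$ of $\Gamma o$ whenever each of its endpoints either lies within $R$ of $\Gamma o$ or belongs to $\Lambda$. We refer to this last property as convexity.

A \emph{cube of level $b$} is a dyadic cube of side $2^{-b}$, and $\cN_b(E)$ denotes the number of such cubes that meet $E$.

\subsection{Two combinatorial tools}

\begin{lem}\label{regular}
Let $f_1,\ldots,f_k$ be maps on a finite non-empty set $S$, and put $K=(\log2|S|)^k$. There is $S'\subset S$ with $|S'|\geq|S|/(2K)$ such that, for each $i$, the cardinalities of the non-empty fibres of $f_i|_{S'}$ differ by a factor of at most $4kK$.
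\end{lem}

\begin{proof}
There are numbers $n_i$ and a subset $S_1$ with $|S_1|\geq|S|/K$ such that the fibre of $f_i$ through any point of $S_1$ has between $n_i$ and $2n_i$ elements in $S$. Then $f_i$ takes at most $|S|/n_i$ values on $S_1$. Delete from $S_1$, as long as possible, any fibre of any $f_i$ with fewer than $n_i/(2kK)$ remaining elements. At most $|S|/(2K)$ points are deleted in all.
\end{proof}

The next result is Bourgain's projection theorem \cite{bou}, in the form given by He \cite[Thm.\ 1]{he}. The dot denotes the Euclidean scalar product.

\begin{thm}\label{bourgain}
Given $0<\alpha<n+1$ and $\beta>0$, there is $\ve>0$ such that the following holds for all large $\tau$. Let $A$ be a subset of the unit ball of $\R^{n+1}$ with $\cN_\tau(A)\geq2^{(\alpha-\ve)\tau}$, and let $\theta$ be a probability measure on the unit sphere. Assume that for all $\rho\geq2^{-\tau}$, all balls $U$ of radius $\rho$ and all unit vectors $z$,
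\[
\cN_\tau(A\cap U)\leq2^{\ve\tau}\rho^\beta\cN_\tau(A),\qquad\theta\{e\mid|e\cdot z|\leq\rho\}\leq2^{\ve\tau}\rho^\beta .
\]
Then there is $e\in\operatorname{supp}\theta$ such that $\cN_\tau(e\cdot A')\geq2^{(\alpha/(n+1)+\ve)\tau}$ for every $A'\subset A$ with $\cN_\tau(A')\geq2^{-\ve\tau}\cN_\tau(A)$.
\end{thm}

\subsection{Diophantine groups}\label{dioph}

The Diophantine property is clearly invariant under conjugation.

\begin{lem}
If the elements of $\Gamma$ have algebraic entries, then $\Gamma$ is Diophantine.
\end{lem}

\begin{proof}
The entries lie in one number field. If $\|\gamma\|\leq T$ then $\gamma$ has word length $O(\log T)$, so the denominators and all Galois conjugates of its entries are bounded by $T^{O(1)}$. Stack the matrices $\gamma-1$, for the elements $\gamma$ in the definition, into one matrix $W$. A non-zero minor of $W$ of maximal size has absolute value at least $T^{-O(1)}$, by Liouville's inequality. Cramer's rule now gives $v'\in\ker W$ with $\|v-v'\|\leq T^{O(1)-A}$. For large $A$ we get $\langle v',v'\rangle>0$, so a multiple of $v'$ lies in $\cS$.
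\end{proof}

By local rigidity, this covers all cocompact $\Gamma$.

\begin{lem}
Let $n=2$. Almost every Schottky group of a given rank $k\geq2$, with respect to Haar measure on the generators, is Diophantine and has $\delta_*=0$.
\end{lem}

\begin{proof}
The marked Schottky groups form a connected open subset of $\mathrm{PSL}(2,\C)^k$. For a non-trivial word $\gamma$ of cyclically reduced length $j$, let $l_\gamma+i\vartheta_\gamma$ be its complex translation length, a locally defined holomorphic function on this set. The pluriharmonic functions $l_\gamma/j$ are locally bounded, hence form a normal family. No limit is constant, because there are Schottky groups for which all $l_\gamma/j$ are as large as we please.

Thus, on a ball, the functions $\vartheta_\gamma/j$ form a relatively compact family modulo constants, with no constant limit. By compactness, near any point each of them has a derivative of bounded positive order which is bounded away from zero. The usual sublevel set estimate then gives, on a smaller ball, the bound $O(j\epsilon^c)$ for the measure of the set where $\dist(\vartheta_\gamma,2\pi\Z)<\epsilon$, with a fixed $c>0$. By the Borel--Cantelli lemma, almost every group satisfies $\dist(\vartheta_\gamma,2\pi\Z)\gg\|\gamma\|^{-A_1}$ for some $A_1$ and all $\gamma\neq e$.

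Consider such a group, and suppose that $\gamma\neq e$, $\|\gamma\|\leq T$, $\|v\|\leq T$ and $\|\gamma v-v\|\leq T^{-A}$. Conjugate by an element of norm $O(T)$ so that the axis of $\gamma$ passes through $o$. Then $\gamma$ becomes a normal matrix with eigenvalues $e^{\pm l_\gamma}$ and $e^{\pm i\vartheta_\gamma}$, all at distance $\gg T^{-A_1}$ from $1$. Hence $\|v\|\ll T^{A_1+2-A}$, which is impossible for $v\in\cS$ if $A>A_1+2$ and $T$ is large. So $\Gamma$ is Diophantine and all $\Gamma_v$ are trivial.
\end{proof}

\begin{remark}
There are also explicit examples. Let $K\subset\C$ be generated by a non-real cube root of $2$. The matrices $\left(\begin{smallmatrix}a+bi&c+di\\-c+di&a-bi\end{smallmatrix}\right)$ with $a,b,c,d\in K$ and $a^2+b^2+c^2+d^2=1$ form a dense subgroup of $\mathrm{SL}(2,\C)$. If the trace $2a$ is real then it is rational, and the real embedding of $K$ shows that $|a|\leq1$. Hence every Schottky group generated by such matrices has $\delta_*=0$, and these groups are dense among all Schottky groups.
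\end{remark}

\section{Counting bounds for orbit points near a hyperplane}

For $v\in\cS$ and $E\subset\cS$ we put
\[
N(v,t,E)=\#\{\gamma\in\Gamma\mid|\gamma|\leq t,\ \gamma^{-1}v\in E\}.
\]
Thus $N(v,t,\cS_R)$ counts the orbit points within distance $t$ of $o$ and distance $R$ of $\Pi_v$. Let $\sigma\in[0,\delta]$ be the least number such that, for all $R$ and all $\ve>0$,
\begin{equation}\label{sigma}
N(v,t,\cS_R)\ll_{R,\ve}2^{(\sigma+\ve)t}\qquad(v\in\cS_R,\ t\geq0).
\end{equation}

\begin{lem}\label{factor}
Let $v\in\cS_R$, $E\subset\cS_R$ and $t\geq\tau\geq D_1$, where $D_1=D+1$. Then
\[
N(v,t,E)\leq\sum_{\gamma_1}N(\gamma_1^{-1}v,\tau,E),
\]
where the sum is over all $\gamma_1\in\Gamma$ with $|\gamma_1|\leq t-\tau+2D_1$ and $\gamma_1^{-1}v\in\cS_{R+D_1}$.
\end{lem}

\begin{proof}
Let $\gamma$ be counted on the left. If $|\gamma|\leq\tau$, take $\gamma_1=e$. Otherwise consider the point of the segment $[o,\gamma o]$ at distance $\tau-D_1$ from $\gamma o$. It lies within $R$ of $\Pi_v$, since both endpoints do, and within $D_1$ of some $\gamma_1o$. This $\gamma_1$ occurs in the sum, and $|\gamma_1^{-1}\gamma|\leq\tau$.
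\end{proof}

\begin{lem}\label{mean}
With $dv$ the invariant measure on $\cS$, we have
\[
\int_{\cS_R}N(v,t,\cS_R)\,dv\asymp_R\sum_{|\gamma|\leq t}2^{-|\gamma|}.
\]
In particular $\sigma\geq\delta-1$.
\end{lem}

\begin{proof}
The condition $\gamma^{-1}v\in\cS_R$ says that $|\langle v,\gamma o\rangle|\leq\sinh(R\ln2)$. This defines a slab of width $\asymp2^{-|\gamma|}$ around a linear hyperplane. Every linear hyperplane is transversal to $\cS$ and meets the sphere $\cS\cap o^\perp$. So the slab cuts out a subset of $\cS_R$ of measure $\asymp2^{-|\gamma|}$.
\end{proof}

The next bound will be applied to stabilizers of hyperplanes, and it is essential that it is uniform in the subgroup.

\begin{lem}\label{subgroup}
Let $\Gamma'\subset\Gamma$ be a subgroup with critical exponent $\delta'$. For all $P,P'\in\HH^{n+1}$ and $\tau\geq1$,
\[
\#\{\gamma\in\Gamma'\mid d(\gamma P,P')\leq\tau\}\ll\tau^22^{\delta'\tau},
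\]
where the implied constant depends only on $\Gamma$.
\end{lem}

\begin{proof}
Let $N'(\tau)$ be the supremum of the left side over $P$ and $P'$. It is $O(1)$ for $\tau\leq4$, so assume $\tau\geq4$. Let $(\nu_P)$ be a $\Gamma'$-invariant conformal density of dimension $\delta'$ (a point mass if $\Gamma'$ is elementary). By symmetry we may assume that the total masses satisfy $\|\nu_P\|\geq\|\nu_{P'}\|$. Fix a small absolute constant $\epsilon>0$. Call a direction at $P$ \emph{heavy} if the boundary points seen within angle $\epsilon$ of it carry more than half of $\nu_P$. We ignore the at most one $\gamma$ with $\gamma P=P'$.

Suppose that the direction from $P$ to $\gamma^{-1}P'$ is not heavy. Let $U_\gamma$ be the set of boundary points which, seen from $\gamma P$, make an angle at least $\epsilon$ with $P'$. Then
\[
\nu_{P'}(U_\gamma)\geq2^{-\delta'\tau}\nu_{\gamma P}(U_\gamma)\geq2^{-\delta'\tau-1}\|\nu_{P'}\|.
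\]
The ray from $P'$ to a point of $U_\gamma$ passes within $O(1)$ of $\gamma P$. So no point lies in more than $O(\tau)$ of the sets $U_\gamma$, and there are $O(\tau2^{\delta'\tau})$ such $\gamma$.

Any two heavy directions make an angle at most $2\epsilon$. Hence, if we move $P$ a distance $2$ in one heavy direction, the new point is within $\tau-1$ of $\gamma^{-1}P'$ for all the remaining $\gamma$. Thus $N'(\tau)\leq N'(\tau-1)+O(\tau2^{\delta'\tau})$, and the lemma follows.
\end{proof}

\section{Non-concentration bounds}

We now show that, compared with the largest possible count \eqref{sigma}, few of the points $\gamma^{-1}v$ fall in any given set of dimension less than $n+1=\dim\cS$. We say that \emph{property $\mathbf P(\alpha)$ holds} if there are $L\geq1$ and $\kappa>0$ such that, for all $R$ and all $\ve>0$,
\begin{equation}\label{P}
N(v,t,E)\ll_{R,\ve}2^{(\sigma+\ve)t-\kappa b}
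\end{equation}
whenever $b\in\Z_{>0}$, $t\geq Lb$, $v\in\cS_R$, $E\subset\cS_R$ and $\cN_b(E)\leq2^{\alpha b}$. Note that $L$ and $\kappa$ do not depend on $R$. By \eqref{sigma} it is enough to verify \eqref{P} for $b$ large in terms of $R$.

\subsection{First version}

\begin{prop}\label{first}
If $\Gamma$ is Diophantine and $\sigma>\delta_*$, then $\mathbf P(\alpha)$ holds for some $\alpha>0$.
\end{prop}

\begin{proof}
Let $b$ be large and $\tau=b/(2A+2)$. Suppose that $|\eta|,|\eta_0|\leq\tau$ and that $\eta^{-1}v$ and $\eta_0^{-1}v$ lie in the same cube $q$ of level $b$. Then $\|\eta\eta_0^{-1}\|\leq2^{2\tau}$ and
\[
\|\eta\eta_0^{-1}v-v\|\ll2^{\tau-b}=2^{-(2A+1)\tau}.
\]
By the Diophantine property with $T=2^{2\tau}$, all the elements $\eta\eta_0^{-1}$ lie in a single stabilizer $\Gamma_{v'}$. Lemma \ref{subgroup}, with $P=\eta_0o$ and $P'=o$, gives $N(v,\tau,q\cap\cS)\ll\tau^22^{\delta_*\tau}$. With $\alpha=\kappa=(\sigma-\delta_*)/(6A+6)$ we obtain $N(v,\tau,E)\ll2^{\sigma\tau-\kappa b}$, uniformly for $v\in\cS_{R+D_1}$. Now \eqref{P} follows from Lemma \ref{factor} and \eqref{sigma}.
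\end{proof}

\subsection{Increasing the dimension}

The following proposition is the central step of the paper.

\begin{prop}\label{step}
Assume $\sigma>n-2$, and let $0<\alpha<n+1$. There is $\kappa\in(0,\alpha)$ such that the following holds for every $R$ and all integers $\tau$ large in terms of $R$. If $E\subset\cS_R$ and $\cN_{4\tau}(E)\leq2^{(4\alpha+\kappa)\tau}$, then
\[
E'=\{v\in\cS_R\mid N(v,\tau,E)\geq2^{(\sigma-\kappa)\tau}\}
\]
is a union of sets $E'_b$, $3\tau\leq b\leq5\tau$, with $\cN_b(E_b')\leq2^{(\alpha-\kappa)b}$.
\end{prop}

\begin{proof}
Suppose not. Then there is a sequence of counterexamples $(\kappa,R,\tau,E)$ with $\kappa\to0$, in which $\tau$ grows as fast as we wish. We write $U\lesssim V$ if $U\leq2^{o(\tau)}V$ along the sequence, and $U\approx V$ if also $V\lesssim U$. We let $\tau$ grow so fast that the constants depending on $R$ below are all $\approx1$, and that \eqref{sigma} takes the form
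\begin{equation}\label{sigma2}
N(v,t,\cS_{R'})\lesssim2^{\sigma t}\qquad\big(R'=R+O(1),\ v\in\cS_{R'},\ t\leq2\tau\big).
\end{equation}

\emph{Step 1: a well-spaced subset of $E'$.} Let $A$ be a maximal subset of $E'$ such that
\begin{equation}\label{frost}
|A\cap q|\leq2^{(\alpha-\kappa)(5\tau-b)}\quad\text{for every cube $q$ of level }b\in[3\tau,5\tau].
\end{equation}
By maximality, each point of $E'$ lies in a cube for which the left side of \eqref{frost} is at least half the right side. The maximal such cubes are disjoint and cover $E'$. Since we have a counterexample, more than $2^{(\alpha-\kappa)b}$ of them have the same level $b$. Hence $|A|\geq\frac122^{5(\alpha-\kappa)\tau}$. After discarding points we may assume $|A|\approx2^{5\alpha\tau}$.

\emph{Step 2: the directions.} As $\sigma>0$, there is $\tau'=\tau-o(\tau)$ such that $N(v,\tau',\cS_R)\leq\frac122^{(\sigma-\kappa)\tau}$ for all $v\in\cS_R$. For $v\in\cS_R$ put
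\[
Y(v)=\{\eta\in\Gamma\mid\tau'<|\eta|\leq\tau,\ \eta^{-1}v\in\cS_{R+1}\}.
\]
By \eqref{cartan},
\begin{equation}\label{near}
|\langle v,\xi_\eta\rangle|\lesssim2^{-\tau}\qquad(\eta\in Y(v)).
\end{equation}
Let $\beta=(\sigma-n+2)/2>0$. We claim that for all unit vectors $z\in v^\perp$ and all $2^{-\tau}\leq\rho\leq1$,
\begin{equation}\label{dir}
\#\{\eta\in Y(v)\mid|\langle z,\xi_\eta\rangle|\leq\rho\}\lesssim\rho^\beta2^{\sigma\tau}.
\end{equation}
Indeed, by \eqref{near} each $\xi_\eta$ is at distance $\lesssim2^{-\tau}$ from the $(n-1)$-sphere $C_v$. On this sphere $\langle z,\cdot\rangle$ is an affine function of supremum norm $\approx1$. So the $\xi_\eta$ in \eqref{dir} are covered by $\lesssim\rho^{-(n-2)/2}$ balls of radius $\rho^{1/2}=2^{-j}$. For the $\eta$ belonging to one ball, all segments $[o,\eta o]$ pass within $O(1)$ of one orbit point $\gamma_1o$ with $|\gamma_1|=j+O(1)$. Then $\gamma_1^{-1}v\in\cS_{R+O(1)}$ and $|\gamma_1^{-1}\eta|\leq\tau-j+O(1)$. By \eqref{sigma2} there are $\lesssim\rho^{\sigma/2}2^{\sigma\tau}$ such $\eta$, and \eqref{dir} follows.

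\emph{Step 3: entropy.} Consider
\[
S=\{(v,\eta)\mid v\in A,\ \eta\in Y(v),\ \eta^{-1}v\in E\},\qquad|S|\approx2^{(5\alpha+\sigma)\tau}.
\]
We define the following maps on $S$. For $j=3,4,5$ let $q_j$ be the cube of level $j\tau$ containing $v$; by \eqref{frost}, $q_5$ determines $v$. Let $q'$ be the cube of level $4\tau$ containing $\eta^{-1}v$. Let $p=\lfloor2^{5\tau}\langle v,\xi_\eta\rangle\rfloor$. Let $p'$ be the cube of level $4\tau$ containing the projection of $v$ onto the Euclidean orthogonal complement of $\xi_\eta$.

We replace $S$ by the subset which Lemma \ref{regular} provides for the four maps $v$, $q_4$, $(q_4,\eta)$ and $(q_4,\eta,p)$, and choose $(v,\eta)$ uniformly at random in it. We write $h(\cdot)$ and $h(\cdot\mid\cdot)$ for limits of Shannon entropies divided by $\tau$, passing to a subsequence so that these exist. Put $h_j=h(q_j)$.

If $v^*\in A$ lies in the same cube of level $3\tau$ as $v$, then $\eta\in Y(v^*)$. Hence $h(\eta\mid q_3)\leq\sigma$. Since $h(v,\eta)=5\alpha+\sigma$ and $h_5\leq5\alpha$, we get, using also \eqref{frost},
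\begin{equation}\label{ent}
h(\eta\mid q_j)=\sigma\quad(j=3,4,5),\qquad h_3\geq3\alpha,\quad h_4\geq4\alpha,\quad h_5=5\alpha.
\end{equation}
Similarly, if $v'$ is any point of $E\cap q'$ then $\eta v'\in\cS_{R+1}$. So \eqref{sigma2}, applied to $v'$ and $\eta^{-1}$, gives $h(\eta\mid q')\leq\sigma$. Hence $h(q',\eta)\leq4\alpha+\sigma$.

By \eqref{cartan} and $\|\eta\|\leq2^\tau$, the pair $(q',\eta)$ determines $q_3$, $p'$ and $p$ up to $2^{o(\tau)}$ choices. Also $(q_4,\eta)$ determines $p'$ up to $O(1)$ choices. The chain rule therefore gives
\[
h(q',\eta)\geq h_3+h(\eta\mid q_3)+h(p'\mid q_3,\eta)+h(p\mid q_4,\eta),
\]
and so
\begin{equation}\label{chain}
4\alpha\geq h_3+h(p'\mid q_3,\eta)+h(p\mid q_4,\eta).
\end{equation}

\emph{Step 4: two projection inequalities.} We claim that
\begin{equation}\label{sub}
h(p\mid q_4,\eta)\geq\frac{h_5-h_4}{n+1},\qquad h(p'\mid q_3,\eta)\geq\frac{n(h_4-h_3)}{n+1}.
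\end{equation}
Let $\boldsymbol\eta=(\eta_1,\ldots,\eta_{n+1})$ be copies of $\eta$ which are independent given $v$, and define $\xi_i,p_i,p_i'$ accordingly. By \eqref{ent} we have $h(\boldsymbol\eta\mid q_j)=(n+1)\sigma$ for $j=3,4,5$. Hence
\begin{equation}\label{indep}
h(q_4\mid q_3,\boldsymbol\eta)=h_4-h_3,\qquad h(q_5\mid q_4,\boldsymbol\eta)=h_5-h_4.
\end{equation}
Given $v$, each $\eta_i$ is uniform on a subset of $Y(v)$ with $\approx2^{\sigma\tau}$ elements. Apply \eqref{dir} successively, with $z$ Lorentz orthogonal to $v,\xi_1,\ldots,\xi_{i-1}$. It follows that, with probability $1-o(1)$, the vectors $v,\xi_1,\ldots,\xi_{n+1}$ form a basis whose determinant has absolute value $\approx1$. The exceptional event changes the entropies by $o(\tau)$ and may be ignored.

For $v,v'\in\cS$ we have
\begin{equation}\label{quad}
|\langle v'-v,v\rangle|=\tfrac12|\langle v'-v,v'-v\rangle|\leq\|v'-v\|^2.
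\end{equation}
If $v$ and $v'$ give the same $q_4,p_1,\ldots,p_{n+1}$ for the same $\boldsymbol\eta$, then $v'-v$ has product $O(2^{-5\tau})$ with each basis vector, so $\|v'-v\|\lesssim2^{-5\tau}$. Thus $h(q_5\mid q_4,\boldsymbol\eta)\leq\sum_ih(p_i\mid q_4,\eta_i)$. With \eqref{indep} this is the first inequality.

For the second, fix a point $v^*\in A$ in each cube $q_3$, and write
\[
v-v^*=c_0v^*+c_1\xi_1+\cdots+c_{n+1}\xi_{n+1}.
\]
All $|c_i|$ are $\lesssim2^{-3\tau}$. Taking the product with $v^*$ and using \eqref{near} and \eqref{quad}, we find $|c_0|\lesssim2^{-4\tau}$. Put $\bar c_i=\lfloor2^{4\tau}c_i\rfloor$ for $1\leq i\leq n+1$. Given $(q_3,\boldsymbol\eta)$, and up to $2^{o(\tau)}$ choices, the vector $(\bar c_i)$ determines $q_4$, while $p_i'$ determines $(\bar c_j)_{j\neq i}$. By Han's inequality,
\[
n\,h(q_4\mid q_3,\boldsymbol\eta)\leq\sum_ih\big((\bar c_j)_{j\neq i}\mid q_3,\boldsymbol\eta\big)\leq(n+1)\,h(p'\mid q_3,\eta),
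\]
which completes the proof of \eqref{sub}.

\emph{Step 5: the contradiction.} By \eqref{chain}, \eqref{sub} and \eqref{ent},
\[
4\alpha\geq\frac{h_3+(n-1)h_4+h_5}{n+1}\geq4\alpha.
\]
So equality holds throughout. In particular $h_4=4\alpha$ and $h(p\mid q_4,\eta)=\alpha/(n+1)$.

Fix a value $q$ of $q_4$. Let $A_q$ and $Y_q$ be the sets of $v$ and of $\eta$ which occur together with it in $S$, and let $A_{q,\eta}=\{v\in q\mid(v,\eta)\in S\}$. Since the four maps in Step 3 have fibres of essentially constant size, the entropies above translate into cardinalities:
\[
|A_q|\approx|A_{q,\eta}|\approx2^{\alpha\tau},\qquad|Y_q|\approx2^{\sigma\tau},\qquad\cN_{5\tau}\big(\langle A_{q,\eta},\xi_\eta\rangle\big)\approx2^{\alpha\tau/(n+1)},
\]
for \emph{every} $\eta\in Y_q$. Pick $v^*\in A_q$. Project $A_q-v^*$ along $v^*$ onto the $(n+1)$-dimensional space $v^{*\perp}$; by \eqref{quad} this moves points by $\lesssim2^{-8\tau}$. Then dilate by a small constant times $2^{4\tau}$. By \eqref{frost}, the resulting set satisfies the hypotheses of Theorem \ref{bourgain} with non-concentration exponent $\alpha$.

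By \eqref{near}, the functionals $\langle\cdot,\xi_\eta\rangle$ have norm $\approx1$ on $v^{*\perp}$. Since $Y_q\subset Y(v^*)$, the bound \eqref{dir} shows that the distribution of their directions, for $\eta$ uniform in $Y_q$, satisfies the hypothesis on $\theta$ with exponent $\beta$. Theorem \ref{bourgain}, with exponent $\min(\alpha,\beta)$, now gives a fixed $\ve>0$ and some $\eta\in Y_q$ with
\[
\cN_{5\tau}\big(\langle A_{q,\eta},\xi_\eta\rangle\big)\gtrsim2^{(\alpha/(n+1)+\ve)\tau}.
\]
This is a contradiction.
\end{proof}

\subsection{Strong version}

\begin{thm}\label{strong}
Assume that $\Gamma$ is Diophantine and $\sigma>\max(\delta_*,n-2)$. Then $\mathbf P(\alpha)$ holds for every $\alpha<n+1$, and $\sigma=\delta-1$.
\end{thm}

\begin{proof}
Let $\alpha$ be the supremum of the exponents for which $\mathbf P$ holds. By Proposition \ref{first}, $\alpha>0$. Suppose that $\alpha<n+1$, and take $\kappa$ from Proposition \ref{step}. Then $\mathbf P(\alpha-\kappa)$ holds, say with constants $L'$ and $\kappa'$.

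Let $b$ be large, $\cN_b(E)\leq2^{(\alpha+\kappa/5)b}$ and $t\geq(2L'+1)b$. With $\tau=\lfloor b/4\rfloor$, Proposition \ref{step} applies to $E$, with $R+D_1$ in place of $R$. Split the sum in Lemma \ref{factor} according to whether $\gamma_1^{-1}v$ lies in $E'$. By $\mathbf P(\alpha-\kappa)$ there are $O(\tau2^{(\sigma+\ve)(t-\tau)-3\kappa'\tau})$ terms of the first kind, each of size $O(2^{(\sigma+\ve)\tau})$. There are $O(2^{(\sigma+\ve)(t-\tau)})$ other terms, each at most $2^{(\sigma-\kappa)\tau}$. This proves $\mathbf P(\alpha+\kappa/5)$, contrary to the choice of $\alpha$.

By Lemma \ref{mean} it remains to rule out $\sigma>\delta-1$. In that case put $3\lambda=\sigma-\max(\delta-1,0)>0$ and
\[
E=\{v\in\cS_{R+D_1}\mid N(v,b,\cS_R)>2^{(\sigma-\lambda)b}\}.
\]
There is $R'$, depending only on $R$, such that $N(v',b,\cS_{R'})>2^{(\sigma-\lambda)b}$ for all $v'\in\cS$ within $2^{-b}$ of $E$. So Lemma \ref{mean} gives
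\[
\cN_b(E)\,2^{-(n+1)b}\,2^{(\sigma-\lambda)b}\ll b\,2^{(\sigma-3\lambda)b},
\]
and $\cN_b(E)\leq2^{(n+1-\lambda)b}$ for large $b$. Let $L$ and $\kappa$ be the constants of $\mathbf P(n+1-\lambda)$. Given a large $t$, apply Lemma \ref{factor} with $\tau=b=\lfloor t/(L+1)\rfloor$, and split the sum according to whether $\gamma_1^{-1}v\in E$. We obtain
\[
N(v,t,\cS_R)\ll_{R,\ve}2^{(\sigma+\ve)t}\big(2^{-\kappa b}+2^{-\lambda b}\big).
\]
As $L$, $\kappa$ and $\lambda$ do not depend on $R$, this contradicts the minimality of $\sigma$.
\end{proof}

\section{The horosphere integral}

In this section $\Gamma$ satisfies the hypotheses of Theorem \ref{thmA}. By Lemma \ref{mean} we have $\sigma\geq\delta-1>\max(\delta_*,n-2)$. Hence $\sigma=\delta-1$, and $\mathbf P(\alpha)$ holds for all $\alpha<n+1$.

Let $r$ be a sufficiently large integer. Let $f$ be supported in $X_R$ with $\|f\|_{C^r}\leq1$, and let $\Gamma g\in X_R$ and $0<y\leq1$. We put
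\[
F_{g,y}(x)=y^{\delta-n}f(\Gamma gu_xa_y),\qquad F^\sharp_{g,y}(x)=y^{\delta-n}1_{X_R}(\Gamma gu_xa_y).
\]
Both functions obey the scaling law
\begin{equation}\label{scale}
F_{g,y}(x_0+\rho x)=\rho^{\delta-n}F_{gu_{x_0}a_\rho,\,y/\rho}(x).
\end{equation}
Points $x\in\R^n$ always range over a bounded set. Implied constants may depend on this set and on $\Gamma$, $R$, $B$ and $\ve$, but exponents depend only on $\Gamma$. We are therefore free to enlarge $R$ a bounded number of times.

Fix a smooth radial probability density $\Psi$ supported in the unit ball of $\R^n$. Put $\Psi_w(x)=w^{-n}\Psi(x/w)$ and $\psi_w=\Psi_{w/2}-\Psi_w$. Our goal is to show that the integral of $F_{g,y}*\psi_w$ over any piece is bounded by a power of $w$.

\subsection{A priori bounds and thick pieces}\label{apriori}

By convexity there is $R'$ such that
\begin{equation}\label{convex}
F^\sharp_{g,y}(x)\neq0,\quad y\leq\rho\leq1,\quad|x'-x|\ll\rho\quad\Longrightarrow\quad\Gamma gu_{x'}a_\rho\in X_{R'}.
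\end{equation}

\begin{lem}\label{crude}
Let $\phi$ be a piece and let $0<\rho,w\leq1$.
\begin{enumerate}
\item[(i)] The integral of $F^\sharp_{g,y}$ over a ball of radius $\rho$ is $O(\rho^\delta)$.
\item[(ii)] The set $Z_\rho$ of all $s\in\B$ such that $\Gamma gu_{\phi(s)}a_{\rho'}\in X_{R'}$ for every $\rho'\in[\rho,1]$ can be covered by $O(\rho^{1-\delta-\ve})$ balls of radius $\rho$.
\item[(iii)] The integral of $F^\sharp_{g,y}$ over the $O(w)$-neighbourhood of $\phi(\B)$ is $O(w^{1-\ve})$.
\item[(iv)] If $w\leq y$, then $\int_\B|F_{g,y}*\psi_w|(\phi(s))\,ds\ll(w/y)\,y^{-\ve}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) There are $O(y^{-\delta})$ orbit points within distance $\log(1/y)+O(1)$ of $go$, and each accounts for a set of $x$ of volume $O(y^n)$. This settles $\rho=1$. The case $y\leq\rho\leq1$ follows by \eqref{scale} and \eqref{convex}. For $\rho<y$ we use $y^{\delta-n}\rho^n\leq\rho^\delta$.

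(ii) Suppose first that $\phi$ is affine. Then the points $gu_{\phi(s)}a_\rho o$ lie on a geodesic hyperplane at bounded distance from $go$, and $\rho$-separated values of $s$ give uniformly separated points. So the bound follows from \eqref{sigma}. In general, let $J(\rho)$ be the covering number in question. If $s_0\in Z_\rho$, then on the ball of radius $2\sqrt\rho$ about $s_0$ the map $\phi$ is within $O(\rho)$ of an affine map. Applying the affine case to $gu_{\phi(s_0)}a_{\sqrt\rho}$, and using $Z_\rho\subset Z_{\sqrt\rho}$, we get
\[
J(\rho)\leq C\rho^{(1-\delta-\ve)/2}J(\sqrt\rho),
\]
with $C$ independent of $\rho$. Iterating this $O(\log\log(4/\rho))$ times gives (ii), with $2\ve$ in place of $\ve$.

(iii) For $w\geq y$, combine \eqref{convex} with (i) and (ii) for $\rho=w$. For $w<y$, the relevant part of the neighbourhood consists of $O(y^{1-\delta-\ve})$ sets of volume $O(y^{n-1}w)$.

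(iv) We have $|\nabla F_{g,y}|\ll y^{-1}F^\sharp_{g,y}$ and $\int\psi_w=0$, so the integrand is $O(y^{\delta-n}w/y)$. By (ii) it is supported on a set of measure $O(y^{n-\delta-\ve})$.
\end{proof}

Our only spectral input is the following theorem of Mohammadi and Oh \cite[Thm.\ 1.4]{MO1}, which applies because $\delta>n-1$. There is $\kappa_0>0$ such that, for smooth $f,f'$ supported in a fixed compact set,
\begin{equation}\label{mix}
y^{\delta-n}\int_Xf(\omega a_y)f'(\omega)\,d\omega=m(f)\,m_*(f')+O\big(y^{\kappa_0}\|f\|_{C^r}\|f'\|_{C^r}\big).
\end{equation}
Here $d\omega$ is Haar measure, and $m$ and $m_*$ are the two Burger--Roblin measures. The support of $m$ is $\{\Gamma g\mid g\infty\in\Lambda\}$. Let $P$ be the stabilizer in $G$ of the boundary point $0$. In the coordinates $gu_xp$, $p\in P$, we have $d\omega=dx\,dp$ and $dm_*=c(p)\,d\mu_g(x)\,dp$ for a smooth measure $dp$ and a smooth function $c$. We normalize $m_*$ by $c(e)=1$, and $m$ by \eqref{mix}.

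\begin{lem}\label{thick}
There is $\kappa_1>0$ such that, for $0<w\leq1$,
\[
F_{g,y}*\Psi_w(x_0)=m(f)\,\mu_g*\Psi_w(x_0)+O(y^{\kappa_1}w^{-n-r}).
\]
\end{lem}

\begin{proof}
This is Margulis' thickening argument. Apply \eqref{mix} with $f'$ the sum over $\Gamma$ of the function $gu_xp\mapsto\Psi_w(x_0-x)\zeta(p)$, where $\zeta$ is a smooth probability density on the $\epsilon$-ball about $e$ in $P$. On that ball $a_y^{-1}pa_y=e+O(\epsilon)$. By Lemma \ref{crude}(i), the total error is $O\big(\epsilon w^{-n}+y^{\kappa_0}\epsilon^{-O(1)}w^{-n-r}\big)$. Now take $\epsilon$ to be a small power of $y$.
\end{proof}

\subsection{The horosphere integral for flat pieces}

We regard $\R^{n-1}$ as the hyperplane $x_n=0$ in $\R^n$. Fix $\chi\in C_c^\infty(\R^{n-1})$ with $\chi\geq0$ and $\sum_{j\in\Z^{n-1}}\chi(s-j)=1$, and put
\[
\cI_{y,w}(g)=\int_{\R^{n-1}}(F_{g,y}*\psi_w)(s)\,\chi(s)\,ds=\int_{\R^n}F_{g,y}(x)K_w(x)\,dx.
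\]
The kernel $K_w(x)=\int\psi_w(x-s)\chi(s)\,ds$ is supported in $|x_n|\leq w$ and satisfies
\begin{equation}\label{K}
|K_w|\ll w^{-1},\qquad|\partial_iK_w|\ll w^{-1}\quad(i<n),\qquad|\partial_nK_w|\ll w^{-2}.
\end{equation}
By Lemma \ref{crude}(iii) we always have $\cI_{y,w}(g)\ll w^{-\ve}$. We first improve this outside a small set of hyperplanes, by Kaufman's Fourier proof of Marstrand's projection theorem.

\begin{lem}\label{bad}
There are $\lambda>0$ and $\alpha<n+1$ such that, for $w=2^{-b}$ with $b$ large in terms of $R$, the set
\[
E=\{gv_0\mid|g|\leq R,\ |\cI_{y,w}(g)|>w^\lambda\}\subset\cS_R
\]
satisfies $\cN_b(E)\leq2^{\alpha b}$.
\end{lem}

\begin{proof}
Write $\cI=\cI_{y,w}$ and $c=(\delta-n+1)/2$, so that $0<c\leq\frac12$ and $1+c<\delta$. We claim that
\begin{equation}\label{L2}
\int_{|g|\leq R+1}|\cI(g)|^2\,dg\ll w^c.
\end{equation}
By the invariance of Haar measure it suffices to prove, for fixed $g$, the same bound for the integral of $|\cI(gu_xk)|^2$ over $|x|\leq1$ and rotations $k\in\SO(n)$. Now
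\[
\cI(gu_xk)=\int F^k(x+kx')K_w(x')\,dx',
\]
where $F^k$ is defined like $F_{g,y}$ but with the right translate of $f$ by $k$, and is cut off outside a fixed large ball. By the Sobolev inequality on $\SO(n)$, applied in the superscript variable, it is enough to prove the bound with $F^k$ replaced by a single function $F$ supported in that ball and satisfying $|F|\ll F^\sharp_{g,y}$.

We have $\widehat K_w(\xi)=\widehat\chi(\xi_1,\ldots,\xi_{n-1})\widehat\psi_1(w\xi)$. Here $|\widehat\psi_1(w\xi)|^2\ll(w|\xi|)^c$, and the average of $|\widehat\chi|^2$ over the sphere of radius $|\xi|$ in $\R^n$ is $O(|\xi|^{1-n})$. By Plancherel's formula the integral is therefore
\[
\ll w^c\int|\widehat F(\xi)|^2|\xi|^{1+c-n}\,d\xi\ll w^c\iint\frac{|F(x)F(x')|}{|x-x'|^{1+c}}\,dx\,dx'\ll w^c,
\]
where the last step uses Lemma \ref{crude}(i). This proves \eqref{L2}.

Next let $Z$ be a unit vector in the Lie algebra of $G$, and $Z^\flat$ the polynomial vector field which it induces on $\R^n$. We can write $\exp(tZ)u_x=u_{x(t)}p(t)$ with $p(t)\in P$, and then $a_y^{-1}p(t)a_y=e+O(t)$. So the derivative of $F_{g\exp(tZ),y}$ at $t=0$ is $Z^\flat\cdot\nabla F_{g,y}+O(F^\sharp_{g,y})$. Integrating by parts,
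\[
|Z\cI(g)|\ll\int F^\sharp_{g,y}\big(|K_w|+|\operatorname{div}(K_wZ^\flat)|\big)\,dx.
\]
By \eqref{K} and Lemma \ref{crude}(iii) this is $O(w^{-1-\ve})$. If $Z$ lies in the Lie algebra of $H$, then $Z^\flat$ is tangent to $x_n=0$. Its last component is then $O(w)$ on the support of $K_w$, and the bound improves to $O(w^{-\ve})$.

Consequently, if $|\cI(g)|>w^\lambda$, then $|\cI|>w^\lambda/2$ on a neighbourhood of $g$ of size $w^{2\lambda}$ along $H$ and $w^{1+2\lambda}$ in the $n+1$ transversal directions. This neighbourhood has measure $\asymp w^{n+1+2\lambda\dim G}$, and its image in $\cS$ lies within $w$ of $gv_0$. Hence \eqref{L2} gives
\[
\cN_b(E)\,w^{n+1+2\lambda(\dim G+1)}\ll w^c.
\]
We may take $\lambda=c/(8\dim G)$ and $\alpha=n+1-c/2$.
\end{proof}

\begin{prop}\label{flat}
There is $\kappa_2>0$ such that, for all convex subsets $U$ of a fixed bounded set in $\R^{n-1}$ and all $0<w\leq1$,
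\[
\int_U(F_{g,y}*\psi_w)(s)\,ds\ll w^{\kappa_2}.
\]
\end{prop}

\begin{proof}
We may assume that $|g|\leq R$ and that $w$ is small. Take $\lambda$ and $\alpha$ from Lemma \ref{bad}, and $L$ and $\kappa$ from $\mathbf P(\alpha)$. Put
\[
b=\Big\lfloor\frac{\log(1/w)}{L+1}\Big\rfloor,\qquad\rho=2^bw,
\]
so that $\log(1/\rho)\geq Lb$. If $\rho<y$ then $w/y<2^{-b}$, and we are done by Lemma \ref{crude}(iv). So assume $\rho\geq y$, and insert the partition of unity $\chi(s/\rho-j)$.

There are $O(\rho^{2-n})$ indices $j$ for which the support of $\chi(\cdot/\rho-j)$ meets the boundary of $U$. By \eqref{scale}, \eqref{convex} and Lemma \ref{crude}(iii), each of them contributes $O(\rho^{\delta-1}2^{\ve b})$. Every other non-zero term equals
\[
\rho^{\delta-1}\,\cI_{y/\rho,\,2^{-b}}(gu_{\rho j}a_\rho).
\]
For such a term \eqref{convex} allows us to write $gu_{\rho j}a_\rho=\gamma_jg_j$ with $\gamma_j\in\Gamma$ and $|g_j|\leq R'$. Here $|\gamma_j|\leq\log(1/\rho)+O(1)$, and each element of $\Gamma$ occurs for $O(1)$ indices. Since $u_{\rho j}a_\rho\in H$, we have $g_jv_0=\gamma_j^{-1}(gv_0)$.

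Let $E$ be the set of Lemma \ref{bad} for the parameters $R'$, $y/\rho$ and $2^{-b}$. By \eqref{sigma} there are $O(\rho^{1-\delta-\ve})$ non-zero terms, and those with $g_jv_0\notin E$ are at most $\rho^{\delta-1}2^{-\lambda b}$. By \eqref{P} there are $O(\rho^{1-\delta-\ve}2^{-\kappa b})$ terms with $g_jv_0\in E$, and each is $O(\rho^{\delta-1}2^{\ve b})$. Altogether the integral is
\[
\ll w^{-\ve}\big(\rho^{\delta-n+1}+2^{-\lambda b}+2^{-\kappa b}\big).
\]
Each term in the bracket is bounded by a fixed positive power of $w$, so we conclude by taking $\ve$ small.
\end{proof}

\subsection{The horosphere integral for curved pieces}

\begin{prop}\label{curved}
There is $\kappa_3>0$ such that, for every piece $\phi$ and all $0<w\leq1$,
\[
\int_\B(F_{g,y}*\psi_w)(\phi(s))\,ds\ll w^{\kappa_3}.
\]
\end{prop}

\begin{proof}
Put $\rho=w^{2/3}$. If $\rho<y$ we use Lemma \ref{crude}(iv). Otherwise cut $\B$ into boxes by a grid of mesh $\rho$. By \eqref{convex} and Lemma \ref{crude}(ii), only $O(\rho^{1-\delta-\ve})$ boxes contribute, and $\Gamma gu_{\phi(s_0)}a_\rho\in X_{R'}$ for any point $s_0$ of such a box.

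On this box we replace $\phi$ by its affine approximation at $s_0$. Points move by $O(\rho^2)=O(w^{4/3})$. After integration in $s$, the kernel changes by $O(w^{1/3}w^{-1})$ on an $O(w)$-neighbourhood of the affine piece. By \eqref{scale} and Lemma \ref{crude}(iii), the resulting error is $O(\rho^{\delta-1}w^{1/3-\ve})$.

Now rescale by \eqref{scale} and rotate the affine piece into $\R^{n-1}$. The rotation replaces $f$ by a right translate under $\SO(n)$, which is harmless. Proposition \ref{flat} shows that the affine piece contributes $O(\rho^{\delta-1}(w/\rho)^{\kappa_2})$. Summing over the boxes gives $O\big(w^{-2\ve}(w^{1/3}+w^{\kappa_2/3})\big)$.
\end{proof}

\section{The main theorems}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Theorem \ref{strong}, $\sigma\leq\max(\delta-1,\delta_*,n-2)$. Let $\xi\in C_v\cap\Lambda$. The point at distance $t$ on the ray from $o$ to $\xi$ is at bounded distance both from $\Pi_v$ and from some orbit point $\gamma o$. Then $\xi$ is within $O(2^{-t})$ of $\xi_\gamma$. By \eqref{sigma}, $C_v\cap\Lambda$ is covered by $O(2^{(\sigma+\ve)t})$ balls of radius $2^{-t}$.
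\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Normalize $f$ as in the previous section. We have
\[
F_{g,y}=F_{g,y}*\Psi_{2^{-j}}+\sum_{i\geq j}F_{g,y}*\psi_{2^{-i}}.
\]
Put $J_j=\int_\B(\mu_g*\Psi_{2^{-j}})(\phi(s))\,ds$. By Proposition \ref{curved} and Lemma \ref{thick},
\begin{equation}\label{two}
\int_\B F_{g,y}(\phi(s))\,ds=m(f)J_j+O\big(2^{-\kappa_3j}+y^{\kappa_1}2^{(n+r)j}\big).
\end{equation}
Fix one $f$ with $m(f)>0$, compare two values of $j$, and let $y\to0$. This shows that $J_j$ tends to a limit $\mu_{g,\phi}(\B)=O(1)$, and that
\begin{equation}\label{slice}
\mu_{g,\phi}(\B)=J_j+O(2^{-\kappa_3j}).
\end{equation}
Returning to a general $f$, we take $2^{-j}$ in \eqref{two} to be a small power of $y$. We obtain \eqref{main} with error term $O(y^\kappa)$, where we may assume $\kappa<\delta-1$.

To bring in $\ell$, fix $s_0\in\B$. If $\Gamma gu_{\phi(s_0)}a_\ell\notin X_{R'}$, then by \eqref{convex} the left side of \eqref{main} vanishes for all $y\leq\ell$, and hence so does the main term. Otherwise apply the case just proved to $gu_{\phi(s_0)}a_\ell$, to $y/\ell$ and to the piece $s\mapsto(\phi(s_0+\ell s)-\phi(s_0))/\ell$. By \eqref{scale} this gives \eqref{main}, together with
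\begin{equation}\label{frostman}
\mu_{g,\phi}(\B)\ll\ell^{\delta-1}.
\end{equation}

All of this applies to every sub-box of $\B$. Since $\delta-1>n-2$, the bound \eqref{frostman} shows that any weak limit of the positive measures $(\mu_g*\Psi_{2^{-j}})(\phi(s))\,ds$ vanishes on faces of boxes. Hence these measures converge weakly, to a measure $\mu_{g,\phi}$ which takes the values above on boxes. Its support is as claimed, because $\mu_g$ is supported on $g^{-1}\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By subdivision, Theorem \ref{thmA} applies to boxes of any fixed size. Let $\phi_0$ be the inclusion of $[-1,1]^{n-1}$ in $\R^n$. Choose $h_0\in H$ such that this cube and its image under $h_0$ cover $C_{v_0}$. Let $\Theta(g)$ be the sum of the total masses of $\mu_{g,\phi_0}$ and $\mu_{gh_0,\phi_0}$. By \eqref{main}, $\Theta$ is a locally uniform limit of continuous functions, and so it is continuous.

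Let $v=gv_0$. Take $f\geq0$ equal to $1$ on a large compact set. By convexity, the integrand in \eqref{main} equals $1$ within distance $y$ of any $s$ with $gs\in\Lambda$. Hence the number of balls of radius $y$ needed to cover $C_v\cap\Lambda$ is
\begin{equation}\label{cover}
\ll y^{1-\delta}\big(\Theta(g)+y^\kappa\big).
\end{equation}
So $C_v\cap\Lambda$ always has finite Hausdorff measure in dimension $\delta-1$. If $\Theta(g)=0$, its upper box dimension is at most $\delta-1-\kappa$. If $\Theta(g)>0$, its Hausdorff measure is positive, by \eqref{frostman} and the mass distribution principle.

Let $\cO$ be the set of $v$ for which this Hausdorff measure is positive. It is $\Gamma$-invariant and contained in $\cS_\Lambda$. It is open, since it equals $\{gv_0\mid\Theta(g)>0\}$. To see that it is non-empty, integrate \eqref{slice} over parallel flat pieces filling a box whose interior has positive $\mu_e$-measure. One of these pieces must carry a non-zero slice, and its sphere then belongs to $\cO$ by \eqref{frostman}.

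Let $gv_0\in\cO$. Since $u_sa_y\in H$ for $s\in\R^{n-1}$, formula \eqref{main} shows that the closure of $\Gamma gH$ contains the support of $m$, that is, all $\Gamma g'$ with $g'\infty\in\Lambda$. Every point of $\cS_\Lambda$ has the form $g'v_0$ for such a $g'$. So $\Gamma gv_0$ is dense in $\cS_\Lambda$. Every point of $\HH^{n+1}$ has the form $g'o$ for such a $g'$, so the hyperplane is dense in $M$. This proves (i). It also shows that $\cO$ is dense in $\cS_\Lambda$. Hence the closed invariant set $\cS_\Lambda\setminus\cO$ is nowhere dense in $\cS_\Lambda$, which gives (ii).

Finally suppose that $\infty\notin\Lambda$, so that $\mu_e$ has compact support. The density of a projection of $\mu_e*\Psi_{2^{-j}}$ onto a line is given by its integrals over the orthogonal hyperplanes. By \eqref{slice} these densities converge uniformly, with error $O(2^{-\kappa_3j})$, and their derivatives are $O(2^{(n+1)j})$. So the limit is H\"older continuous, and it is the density of the projection of $\mu_e$. The projection of $\Lambda$ is the closure of the open set where this density is positive.
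\end{proof}

\begin{remark}\label{final}
The number $\delta-1$ in the hypothesis on $\delta_*$ cannot be increased. Suppose that $\Gamma_v$ has critical exponent $\delta'>\delta-1$. By the theorem of Bishop and Jones \cite{BJ}, its limit set, which lies in $C_v\cap\Lambda$, has Hausdorff dimension at least $\delta'$. The argument for \eqref{cover} then shows that the left side of \eqref{main} is unbounded as $y\to0$, for a suitable flat piece.

Theorem \ref{thmB} can also be read backwards. Suppose that $\delta>n-1$ and that $\Gamma$ preserves a lattice in $\R^{n+2}$ on which the Lorentz form is rational, as subgroups of Bianchi groups do. Then $\Gamma$ is conjugate to a group with algebraic entries. The points of $\cS$ proportional to lattice vectors are dense and have discrete orbits, so no open set $\cO$ as in Theorem \ref{thmB} can exist. Hence $\delta_*\geq\delta-1$. In particular, every torsion-free convex cocompact subgroup of a Bianchi group with $\delta>1$ contains, for each $\ve>0$, a Fuchsian subgroup of critical exponent greater than $\delta-1-\ve$.
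\end{remark}

\end{document}
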